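# All unitary solutions of the pentagon identity on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all measurable functions $\varphi:\mathbb R\to\mathbb T$ satisfying $\varphi(p)\varphi(q)=\varphi(q)\varphi(p+q)\varphi(p)$. Up to reflection, they are the constant $1$, Faddeev's quantum dilogarithms, and exactly one further function. This exceptional function is built from the weights $(6,10,15;30)$ of the $E_8$ singularity. No regularity, asymptotic condition or deformation parameter is assumed.

## 1. Introduction

Let $q=x$ and $p=\frac1{2\pi i}\frac d{dx}$ on $L^2(\mathbb R)$, and put $r=p+q$. By a *solution* we mean a measurable function $\varphi$ on $\mathbb R$, defined up to null sets, with $|\varphi|=1$ and
$$\varphi(p)\varphi(q)=\varphi(q)\varphi(r)\varphi(p).\tag{P}$$
If $\varphi(x)$ is a solution, so is $\varphi(-x)$.

### Known results

Let $\operatorname{Re}b>0$, with $b$ real or $|b|=1$. Faddeev's function [F]
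$$\Phi_b(x)=\exp\int_{\mathbb R+i0}\frac{e^{-2ixt}}{4\sinh(bt)\sinh(t/b)}\frac{dt}t$$
is a solution [Wo, FKV, V, G]. We use this and the following standard facts (see the appendix of [FKV]). The function $\Phi_b$ is meromorphic. Its poles are $i(m+\frac12)b+i(n+\frac12)/b$ for integers $m,n\ge0$, and its zeros are their negatives. It satisfies
$$\varphi(x)\varphi(-x)=\lambda e^{i\pi x^2}\quad\text{for a constant }\lambda,\tag{1.1}$$
and, for $\beta=b^{\pm1}$,
$$\varphi(x-i\beta/2)=(1+e^{2\pi\beta x})\,\varphi(x+i\beta/2).\tag{1.2}$$
In any horizontal strip, $\Phi_b(x)=1+O(e^{2\pi y\operatorname{Re}x})$ as $\operatorname{Re}x\to-\infty$, for every $y<\min\operatorname{Re}b^{\pm1}$.

Volkov [V, Theorems 1 and 5] proved the pentagon, "3=4" and Yang–Baxter identities for $\gamma(x)=\Phi_b(-x)$ with $|b|=1$. Andersen and Kashaev [AK] took (P) and (1.1) as the definition of a quantum dilogarithm on a self-dual locally compact abelian group. Kashaev [K] extended the Yang–Baxter equation to that setting.

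Further examples are known on other groups [AK, GK, BKMS]. Radchenko and Wheeler [RW] proved rigidity for a modified equation on finite groups. Woronowicz [Wo] proved uniqueness for the quantum exponential equation, in which $b$ is prescribed. To my knowledge, $\Phi_b(\pm x)$ were the only known nonconstant solutions of (P) on $\mathbb R$, and no classification was known.

### New results

Define
$$\Phi_E(x)=\Phi_b(x)\,\frac{1+e^{-5\pi i/6}e^{2\pi x/b}}{1+e^{5\pi i/6}e^{2\pi x/b}},\qquad b=\sqrt{6/5}.$$

**Theorem A.** *The function $\Phi_E$ is a solution and satisfies (1.1). It is not of the form $\Phi_{b'}(\pm x)$ for any $b'$.*

**Theorem B.** *The solutions of (P) are exactly*
$$1,\qquad \Phi_b(\pm x)\quad(b>0,\ \text{or } |b|=1 \text{ and } \operatorname{Re}b>0),\qquad \Phi_E(\pm x).$$

Thus Volkov's Theorem 1 extends to a function outside Faddeev's family, and to no other nonconstant unimodular function apart from its reflection. The 3=4 identity follows from (P) alone [V, §8], and the Yang–Baxter equation follows from (P) and (1.1) [K, Proposition 2]. Hence Theorem A gives:

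**Corollary.** *Let $\varphi=\Phi_E$ and $W_u(x)=e^{2\pi iux}\varphi(x-u)/\varphi(x+u)$. For real $u,v$,*
$$\varphi(-q)\varphi(p)\varphi(q)=\varphi(p)\varphi(-q)\varphi(q)\varphi(p),$$
$$W_u(p)W_{u+v}(q)W_v(p)=W_v(q)W_{u+v}(p)W_u(q).$$

By (1.2), $\Phi_E(x)=\Phi_b(x+i/b)\Phi_b(x-i/b)/\Phi_b(x)$. With $Q=1/\sqrt{30}$ this reads
$$\Phi_E(x)=\exp\int_{\mathbb R+i0}\frac{e^{-2ixt}\,\sinh(30Qt)}{4\sinh(6Qt)\sinh(10Qt)\sinh(15Qt)}\frac{dt}t .$$
The numbers $(6,10,15;30)$ are the weights and degree of $X^5+Y^3+Z^2$, whose link is the Poincaré sphere. I expect Theorem A to be related to the gauge theory dualities on Seifert manifolds tested in [CKW], but this is not used.

Sections 2–3 prove Theorem A, and Sections 4–7 prove Theorem B.

**Notation and tools.** We write $e(x)=e^{2\pi ix}$, $\hat g(w)=\int g(x)e(-wx)\,dx$, $\operatorname{spec}g=\operatorname{supp}\hat g$ and $g_s(x)=g(x+s)$. We use Wiener's lemma and the basic theory of spectra of bounded functions freely. We also use two classical facts about a bounded holomorphic function on a half-plane:

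* **(H1)** If it decays exponentially along a ray parallel to the boundary, it is zero.
* **(H2)** If it is continuous up to the boundary line, it cannot have different limits at the two ends of that line (Lindelöf).

## 2. The integral form of (P)

For measurable unimodular $\varphi$, put
$$R_w(x)=\varphi(x+w)/\varphi(x),\qquad Z=\varphi(q)^*p\,\varphi(q).$$
Then $e(wZ)=R_w(q)e(wp)$, and (P) says $\varphi(Z)=\varphi(r)\varphi(p)$.

For an operator $T$ whose integral kernel is a Schwartz function, put
$$k_T(z,z')=\operatorname{Tr}\big(Te(zr)e(z'p)\big)=e^{i\pi z^2}\int e(zx)\,T(x+z+z',x)\,dx .$$
The map $T\mapsto k_T$ is an isomorphism onto $\mathcal S(\mathbb R^2)$. For $g,h\in L^\infty$,
$$\operatorname{Tr}\big(Tg(r)h(p)\big)=\langle\hat g\otimes\hat h,k_T\rangle.\tag{2.1}$$
Define $\eta_T\in L^1$ by $\operatorname{Tr}(Th(Z))=(h*\eta_T)(0)$ for all $h\in L^\infty$. Then $\|\eta_T\|_1$ is at most the trace norm of $T$, and
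$$\hat\eta_T(w)=\int R_w(x)T(x+w,x)\,dx=\big\langle\hat R_w(z),\,e^{-i\pi z^2}k_T(z,w-z)\big\rangle.\tag{2.2}$$

Call $\varphi$ *regular of width $Q>0$* if it satisfies (1.1), extends to a zero-free holomorphic function on $|\operatorname{Im}x|<Q/2$, and tends to $1$ as $\operatorname{Re}x\to-\infty$ uniformly on closed substrips. Then $\varphi(x)\sim\lambda e^{i\pi x^2}$ as $\operatorname{Re}x\to+\infty$, and we may define
$$f(w)=\int_{\operatorname{Im}x=y}\varphi(x)e(-wx)\,dx,\qquad I(w,z)=\int_{\mathbb R}R_w(x)e(-zx)\,dx$$
for $0<\operatorname{Im}z<\operatorname{Im}w<y<Q/2$. Both functions are holomorphic and grow at most exponentially in the real directions.

**Lemma 1.** *Let $\varphi$ be regular. Then $f$ has distributional boundary value $\hat\varphi$, and (P) is equivalent to*
$$f(w)I(w,z)=e^{i\pi z^2}f(z)f(w-z).\tag{2.3}$$

*Proof.* As $\sigma\downarrow0$, the functions $\varphi(x+2i\sigma)e^{2\pi\sigma x}$ converge boundedly to $\varphi$. Their Fourier transforms are $e^{-4\pi\sigma(u+i\sigma)}f(u+i\sigma)$. This proves the first claim. By Cauchy's theorem it also gives $\langle\hat\varphi,k\rangle=\int_{\operatorname{Im}w=\sigma}fk$ whenever $k$ is holomorphic in $|\operatorname{Im}w|<Q/2$ with Gaussian decay.

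Take $k_T=e^{-\pi(z-a)^2-\pi(z'-a')^2}$ with $a,a'$ real. Then $T$ has a Gaussian kernel, so $\hat\eta_T$ is such a function $k$. By (2.1), (2.2) and Fubini's theorem, with $w=z+z'$ and $\sigma$ small,
$$\operatorname{Tr}T\big(\varphi(Z)-\varphi(r)\varphi(p)\big)=\iint_{\operatorname{Im}z=\operatorname{Im}z'=\sigma}\big[e^{-i\pi z^2}f(w)I(w,z)-f(z)f(z')\big]k_T\,dz\,dz'.$$
These operators $T$ span a dense subspace of the trace class. The bracket grows at most exponentially, so the integrals vanish for all $a,a'$ exactly when the bracket vanishes. ∎

## 3. Proof of Theorem A

For $b>1$ put $\theta=\pi/b^2$, $v=e^{2\pi x/b}$ and
$$\Psi_b(x)=\Phi_b(x)\frac{1+e^{-i\theta}v}{1+e^{i\theta}v}.$$
This function is unimodular on $\mathbb R$ and satisfies (1.1). It satisfies (1.2) with $\beta=b$, and also
$$\frac{\Psi_b(x-i/2b)}{\Psi_b(x+i/2b)}=\frac{(1+e^{2i\theta}v)(1+e^{-2i\theta}v)}{1+v}.\tag{3.1}$$

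Now let $b^2=6/5$, so that $\theta=5\pi/6$ and $\varphi:=\Psi_b=\Phi_E$. Put $Q=1/\sqrt{30}$ and $c=iQ/2$. Then $b=6Q$ and $1/b=5Q$.

**Three difference equations.** The product of (3.1) at the two points $x\pm i/2b$ is $1+2v\cos3\theta+v^2=1+v^2$. Its product at the three points $x$, $x\pm i/b$ is $(1+v)(1+2v\cos4\theta+v^2)=1+v^3$. Hence (1.2) holds for
$$\beta=6Q,\ 10Q,\ 15Q.$$
For these values $\beta(\beta-Q)$ equals $1,3,7$ respectively, so it is odd.

**Zeros and poles.** The rational factor has poles at $iQ(\frac12+6\mathbb Z)$ and zeros at $iQ(-\frac12+6\mathbb Z)$. Its zeros in the upper half-plane are cancelled by poles of $\Phi_b$. So $\varphi$ has no zeros there, and its only pole with $0\le\operatorname{Im}x<13Q/2$ is a simple pole at $c$. By (1.1), $\varphi$ has no poles in the lower half-plane. In particular it is regular of width $Q$. In horizontal strips, $\varphi-1=O(e^{8\pi Q\operatorname{Re}x})$ as $\operatorname{Re}x\to-\infty$.

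If $\varphi=\Phi_{b'}$, then $b'+1/b'=Q<2$, so $b'$ is not real. This is impossible because all poles of $\varphi$ are imaginary. Also $\Phi_{b'}(-x)$ does not tend to $1$ at $-\infty$.

**The integral identity.** It remains to prove (2.3). As in [V, §§3–4], we compare difference equations. Put $f_0(z)=\kappa e^{-i\pi z^2}\varphi(c-z)$, with $\kappa$ chosen so that $f_0(z)\sim-1/(2\pi iz)$ at $0$. Fix $w$ with $0<\operatorname{Im}w<Q/2$, and write
$$I(z)=I(w,z),\qquad K(z)=e^{i\pi z^2}f_0(z)f_0(w-z).$$
For each of the three values of $\beta$, let
$$(LJ)(z)=(1-e^{2\pi\beta z})J(z)+\big(e^{2\pi\beta w-i\pi\beta^2}-e^{2\pi\beta z+i\pi\beta^2}\big)J(z+i\beta).$$
By (1.2),
$$\frac{K(z+i\beta)}{K(z)}=e^{i\pi\beta^2+2\pi\beta(z-w)}\,\frac{1+e^{-i\pi\beta(\beta-Q)}e^{-2\pi\beta z}}{1+e^{i\pi\beta(\beta+Q)}e^{2\pi\beta(z-w)}}.$$
Since $\beta(\beta-Q)$ is odd, this says $LK=0$.

The function $A(x)=\varphi(x+w-i\beta)/\varphi(x)$ is holomorphic on $0\le\operatorname{Im}x\le\beta$, and
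$$A(x)=(1+e^{2\pi\beta(x+w)-i\pi\beta^2})R_w(x),\qquad A(x+i\beta)=(1+e^{2\pi\beta x+i\pi\beta^2})R_w(x).$$
Split $I=I_-+I_+$ into the integrals over $x<0$ and $x>0$, and apply Cauchy's theorem to $A(x)e(-zx)$ on the two half-strips. This gives
$$LI_\pm(z)=\pm\int_0^{i\beta}A(x)e(-zx)\,dx$$
when $\mp\operatorname{Im}z$ is large. The right side is entire. Hence $I_\pm$ continue meromorphically to $\mathbb C$, and $LI=0$.

So $I/K$ has the periods $6iQ$, $10iQ$ and $15iQ$. Since $6+10-15=1$, it has the period $iQ$.

Consider the strip $\operatorname{Im}w-Q<\operatorname{Im}z<Q$, whose width exceeds $Q$. There $K$ has no zeros, has simple poles at $0$ and $w$, and satisfies $1/K=O(e^{\pi Q|\operatorname{Re}z|})$ at infinity. Subtracting from $R_w$ its leading terms, $1$ at $-\infty$ and $e^{i\pi w^2}e(wx)$ at $+\infty$, shows that
$$I(z)+\frac1{2\pi iz}-\frac{e^{i\pi w^2}}{2\pi i(z-w)}$$
is holomorphic and bounded in the strip. Thus $I/K$ is entire, $iQ$-periodic and $O(e^{\pi Q|\operatorname{Re}z|})$. Since $\pi Q<2\pi/Q$, it is constant. The residues at $0$ give $I=K/f_0(w)$, that is,
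$$\int_{\operatorname{Im}x=\operatorname{Im}w}\frac{\varphi(x)}{\varphi(x-w)}e(-zx)\,dx=f_0(z)\frac{\varphi(c-w+z)}{\varphi(c-w)}\qquad(0<\operatorname{Im}z<\operatorname{Im}w).$$
Let $\operatorname{Re}w\to+\infty$. Dominated convergence gives $f=f_0$. So (2.3) holds, and Lemma 1 proves Theorem A. ∎

## 4. A product on test functions, and the inversion relation

From now on $\varphi\ne1$ is an arbitrary solution. Conjugating (P) by $e(-sq)$ gives
$$\varphi_s(Z)=\varphi_s(r)\varphi_s(p)\qquad(s\in\mathbb R).\tag{4.1}$$
For Schwartz functions $\xi_1,\xi_2$, define $\xi_1\star\xi_2=\eta_T$, where $k_T=\hat\xi_1\otimes\hat\xi_2$. By (2.1) and (4.1),
$$(\varphi*\xi_1)(\varphi*\xi_2)=\varphi*(\xi_1\star\xi_2).\tag{4.2}$$

Let $\mathcal D_W$ be the space of $L^1$ functions with spectrum in $[-W,W]$, and let $\mathcal D=\bigcup_W\mathcal D_W$. Translating $\xi_1$ or $\xi_2$ conjugates $T$ by a Weyl operator, which preserves the trace norm. The trace norm of $T$ is bounded by a Schwartz seminorm of $k_T$. For $\xi_i\in\mathcal D_W$, write $\xi_i=\xi_i*u_W$, where $\hat u_W$ is a dilate of a fixed smooth cutoff. These observations extend $\star$, together with (2.2) and (4.2), to $\mathcal D$, with
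$$\|\xi_1\star\xi_2\|_1\le C_0W^N\|\xi_1\|_1\|\xi_2\|_1\qquad(\xi_i\in\mathcal D_W,\ W\ge1)\tag{4.3}$$
for absolute constants $C_0,N\ge1$. By (2.2), $\operatorname{spec}(\xi_1\star\xi_2)\subset\operatorname{spec}\xi_1+\operatorname{spec}\xi_2$, translations are automorphisms of $\star$, and $\int\xi_1\star\xi_2=\int\xi_1\int\xi_2$.

**Lemma 2.** *The function $\varphi$ satisfies (1.1), and $\operatorname{spec}\varphi=\mathbb R$.*

*Proof.* A product of nonzero entire functions is nonzero, so (4.2) shows that $F=\operatorname{spec}\varphi$ is closed under addition.

Suppose $\varphi$ has period $a$, with Fourier coefficients $c_n$. Average $\varphi_s(p)\varphi(q)\varphi_s(p)^*=\varphi(q)\varphi_s(r)$ over a period to get $\sum|c_n|^2\varphi(x+n/a)=c_0\varphi(x)$. Hence $\sum|c_n|^2e(njw/a)=c_0$ for $w\in F$ and all $j\ge1$. By Dirichlet's approximation theorem the left side comes arbitrarily close to $1$. So $c_0=1$ and $\varphi=1$, which was excluded. Thus $F$ lies in no discrete subgroup.

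As in Volkov's second derivation of the 3=4 identity, apply (P) to the canonical pair $(-q,r)$. This gives $\varphi(-q)\varphi(r)=\varphi(r)\varphi(p)\varphi(-q)$, and therefore
$$\varphi(q)\varphi(-q)\varphi(r)=\varphi(p)\varphi(q)\varphi(-q).$$
Since $\varphi(r)=e^{-i\pi q^2}\varphi(p)e^{i\pi q^2}$, multiplication by $\varphi(x)\varphi(-x)e^{-i\pi x^2}$ commutes with $\varphi(p)$. It then commutes with all $\varphi_s(p)$, and so with $e(wp)$ for all $w\in F$. Since $F$ generates a dense subgroup, this function is constant. That is (1.1).

A closed subsemigroup of $\mathbb R$ is a group or lies in a half-line ending at $0$. So if $F\neq\mathbb R$, we may assume after reflection that $F\subset[0,\infty)$. Then $\varphi$ and $\varphi^*(x)=\overline{\varphi(-x)}$ are boundary values of bounded holomorphic functions on the upper half-plane. The identity $\varphi=\lambda e^{i\pi x^2}\varphi^*$ persists there, so $|\varphi(x+i)|\le e^{-2\pi x}$. This contradicts (H1). ∎

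Consequently $\eta\mapsto\varphi*\eta$ is injective on $L^1$. By (4.2), $(\mathcal D,\star)$ is therefore commutative and associative. From (1.1) we also get
$$R_w(x)=e^{i\pi w^2}e(wx)R_w(-x-w).\tag{4.4}$$

## 5. Every solution tends to 1 at one end

**Proposition 3.** *After replacing $\varphi(x)$ by $\varphi(-x)$ if necessary, $\varphi_t\to1$ in $L^2_{\rm loc}$ as $t\to-\infty$.*

We construct an auxiliary bounded function that satisfies (4.2) at low frequencies and looks like a step function at large scales. Positivity then transfers this information to $\varphi$.

Fix even Schwartz functions $\rho\in\mathcal D_1$, $\zeta_1\in\mathcal D_2$ and $\zeta_2\in\mathcal D_4$, with $\rho\ge0$, $\int\rho=1$, $\hat\zeta_1=1$ on $[-1,1]$ and $\hat\zeta_2=1$ on $[-3,3]$. For $0<\delta\le1$ put $\rho^\delta(x)=\delta\rho(\delta x)$.

### Step 1. A compact set of characters

Let $a_n$ be the supremum of the $L^1$ norms of $\star$-products of $n$ elements of the unit ball of $\mathcal D_8$. By (4.3), $a_n\le C_0(8n)^Na_{\lfloor n/2\rfloor}a_{\lceil n/2\rceil}$. Induction gives $a_n\le A^{n-1}n^{-N}$ with $A=72^NC_0$.

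On the algebra generated by $\mathcal D_8$, define the norm of $\eta$ as $\inf\sum|c_j|A^{n_j}$. The infimum is over finite expressions $\eta=\sum c_j\pi_j$, where $\pi_j$ is such a product of length $n_j$. This norm is submultiplicative and dominates $\|\cdot\|_1$. The completion $\mathfrak B$ is a commutative Banach algebra. It has a strongly continuous translation action and an equivariant contraction into $L^1$, and $\int$ is a character of $\mathfrak B$.

The spectrum of $\rho^\delta$ in $\mathfrak B$ meets the line $\operatorname{Re}z=\frac12$. Otherwise the Riesz calculus would give an idempotent in $\mathfrak B$ of integral $1$. Distinct commuting idempotents are at distance at least $1$, so this idempotent would be translation invariant. Its image in $L^1$ would then be zero, a contradiction.

Let $\Omega$ be the set of $g\in L^\infty$ with $\|g\|_\infty\le A$ and
$$(g*\xi_1)(g*\xi_2)=g*(\xi_1\star\xi_2)\qquad(\xi_1,\xi_2\in\mathcal D_4).$$
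It is translation invariant, and compact and metrizable in the weak\* topology. By the Hahn–Banach theorem, every character of $\mathfrak B$ is given on $\mathcal D_8$ by $\eta\mapsto(g*\eta)(0)$ for some $g\in\Omega$. Therefore:
$$\text{for every }\delta\text{ there is }g\in\Omega\text{ with }\operatorname{Re}(g*\rho^\delta)(0)=\tfrac12.\tag{5.1}$$
Call $g\in\Omega$ *trivial* if $g*\zeta_1=1$. The trivial elements form a closed invariant set $\Omega_0$.

### Step 2. The trivial elements are isolated

Let $|w|\le2$. By (2.2), the Fourier transform of $\rho^\delta\star\zeta_2$ at $w$ equals $\int R_w\rho^\delta+o(1)$, uniformly as $\delta\to0$. By (4.4),
$$\Big|\int R_w(x)e(-wx)\rho^\delta(x)\,dx\Big|=\Big|\int R_w\rho^\delta\Big|+o(1).$$
The functions $R_w$, $1$ and $e(wx)$ are unit vectors in $L^2(\rho^\delta dx)$. Hence
$$2\Big|\int R_w\rho^\delta\Big|^2\le1+|\widehat{\rho^\delta}(w)|+o(1).$$
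So for small $\delta$, at each point of $[-2,2]$, the Fourier transform of $\rho^\delta$ or that of $\zeta_2-\rho^\delta\star\zeta_2$ has modulus at least $1/10$. Wiener's lemma gives
$$\zeta_1=k_1*\rho^\delta+k_2*(\zeta_2-\rho^\delta\star\zeta_2),$$
with $k_i\in L^1$ and $\|\hat k_i\|_\infty\le C$ independently of $\delta$. For $g=1+u\in\Omega$, this yields
$$u*\zeta_1=k_1*(u*\rho^\delta)-k_2*\big((u*\rho^\delta)(g*\zeta_2)\big).\tag{5.2}$$

We claim there is $d>0$ such that
$$\|(g-1)*\rho^\delta\|_\infty\ge2d\qquad\text{for all }g\in\Omega\setminus\Omega_0\text{ and all }\delta\le1.\tag{5.3}$$
Put $\|F\|_{(\ell)}=\sup_a\|F\|_{L^2[a,a+\ell]}$. If $k\in L^1$ and $\|\hat k\|_\infty\le C$, then $\|k*F\|_{(\ell)}\le2C\|F\|_{(\ell)}$ for all bounded $F$, once $\ell$ is large. To see this, split $k$ into a compactly supported part and a small $L^1$ remainder, and use Plancherel's theorem.

The function $\eta=\rho^\delta+\zeta_1-\rho^\delta\star\zeta_1$ has integral $1$, and $u*\eta=-(u*\rho^\delta)(u*\zeta_1)$. For small $\delta'$ we can write $\rho^{\delta'}=k*\eta$ with $\|\hat k\|_\infty\le2$. Using (5.2) with $\delta'$, we get for large $\ell$
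$$\|u*\zeta_1\|_{(\ell)}\le C'\|u*\rho^{\delta'}\|_{(\ell)}\le4C'\|u*\rho^\delta\|_\infty\|u*\zeta_1\|_{(\ell)},$$
where $C'$ depends on neither $g$ nor $\delta$. This proves (5.3).

### Step 3. Invariant measures

Let $m$ be an invariant probability measure on $\Omega$. By the mean ergodic theorem, $(g*\rho^\delta)(0)=(g*\zeta_1*\rho^\delta)(0)$ converges in $L^2(m)$, as $\delta\to0$, to an invariant function $P(g)$.

For an invariant Borel set $E$, the functional $\eta\mapsto\int_E(g*\eta)(0)\,dm$ on $L^1$ is translation invariant. It therefore equals $\int\eta\cdot\int_EP\,dm$. Taking $\eta=\rho^\delta\star\rho^\delta$ and $\delta\to0$ gives $P^2=P$.

Now apply (5.2) in $L^2(m)$ restricted to $\{P=1\}$. By the spectral theorem, convolution by $k_i$ has norm at most $C$ there. Letting $\delta\to0$ shows that almost every $g$ with $P(g)=1$ is trivial. Thus $P=1_{\Omega_0}$.

Let $Y\subset\Omega$ be closed and invariant, $g^n\in Y$ and $\delta_n\to0$. Along a subsequence, the averages over the orbit of $g^n$ with weight $\rho^{\delta_n}$ converge to an invariant probability measure $m$ on $Y$. Then $(g^n*\rho^{\delta_n})(0)\to m(\Omega_0)$. This has three consequences.

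* **(a)** As $\delta\to0$, the values of $g*\rho^\delta$ approach the segment $[0,1]$, uniformly in $g\in\Omega$.
* **(b)** If $Y\cap\Omega_0=\emptyset$, then $g*\rho^\delta\to0$ uniformly for $g\in Y$.
* **(c)** The orbit closure of a nontrivial $g$ carries an invariant probability measure $m$ with $m(\Omega_0)=0$. Indeed, (5.3) gives one with $m(\Omega_0)<1$, and we restrict and normalize it.

### Step 4. Left and right elements

Call a nontrivial $g$ a *left element* if all limit points of $g_s$ as $s\to-\infty$ are trivial. Define *right elements* in the same way with $s\to+\infty$. The usual argument for isolated invariant sets shows that one of the two kinds exists.

By (5.1) and (b), some sequence of nontrivial $g^n$ converges to a trivial element. By (5.3), for large $n$ there is a point $s_n$ nearest to $0$ at which $|(g^n-1)*\rho|=d$, and $|s_n|\to\infty$. Pass to a subsequence along which $s_n$ has constant sign and $g^n_{s_n}\to g$. Then $|(g-1)*\rho|$ equals $d$ at $0$ and is at most $d$ on a half-line. By (5.3), $g$ is a left or a right element.

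Likewise, suppose $g$ is nontrivial and $g_{t_n}$ tends to a trivial element for some $t_n\to+\infty$. Using the last point before $t_n$ at which $|(g-1)*\rho|=d$, we obtain a right element.

### Step 5. The two kinds do not both exist

Let $T_0$ be the projection onto a Gaussian vector, and write $k_{T_0}=\hat a$ with $a\in\mathcal S(\mathbb R^2)$. Define $T$ by
$$k_T(z,z')=k_{T_0}(z,z')\,\widehat{\rho^\delta}(z)\,\widehat{\rho^\delta}(z')\,e(tz).$$
It is an average of unitary conjugates of $T_0$, so it is positive with trace $1$. Hence $\mu_t=\eta_T(-u)\,du$ is a probability measure. For $g\in\Omega$,
$$\int g(s+u)\,d\mu_t(u)=\iint a(x,y)\,(g*\rho^\delta)(s+t-x)\,(g*\rho^\delta)(s-y)\,dx\,dy.\tag{5.4}$$

By (a), fix $\delta_0$ such that $\Theta=g*\rho^{\delta_0}$ has $\operatorname{Re}\Theta\ge-1/10$ for every $g\in\Omega$. By (5.4),
$$\Big|\int\Theta(s+u)\,d\mu_t(u)\Big|\le\min\{M(s),M(s+t)\},\qquad M=k*|g*\rho^\delta|,$$
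where $k\in L^1$ is nonnegative and independent of $\delta$ and $t$. If $g$ is nontrivial, then (c) and $P=1_{\Omega_0}$ show that $\inf M\to0$ as $\delta\to0$.

Suppose there are both a left element and a right element, and fix $\delta$ such that $\inf M<1/10$ for both. For the left element, $\Theta\to1$ at $-\infty$. Choose $s_0$ with $M(s_0)<1/10$ and take $s=s_0-t$. This gives $\mu_t(-\infty,t-C)\le1/5$, with $C$ independent of $t$. For the right element, a fixed $s$ gives in the same way $\mu_t(C,\infty)\le1/5$. For $t>2C$ these bounds contradict $\mu_t(\mathbb R)=1$.

### Step 6. Conclusion

Reflection exchanges the two kinds. So we may assume that there is a left element $g$ and no right element. By Step 4, the limit set of $g_s$ as $s\to+\infty$ misses $\Omega_0$. Given $\varepsilon>0$, (a) and (b) show that for all small $\delta_0$ the function $\Theta=g*\rho^{\delta_0}$ satisfies
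$$-\varepsilon\le\operatorname{Re}\Theta\le1+\varepsilon,\qquad\lim_{s\to-\infty}\Theta(s)=1,\qquad\limsup_{s\to+\infty}|\Theta(s)|\le\varepsilon.\tag{5.5}$$

Take $\delta=1$ in (5.4). As $t\to-\infty$,
$$\int\Theta(s+u)\,d\mu_t(u)\to(\Theta*\nu)(s),$$
where $\nu\in L^1$ is fixed and has integral $1$. Taking $s$ very negative bounds the mass of $\mu_t$ that escapes to $+\infty$ by $O(\varepsilon)$. Taking $s$ very positive does the same for $-\infty$. So $(\mu_{t_n})$ is tight for every sequence $t_n\to-\infty$.

Let $T$ be the operator of Step 5 with $\delta=1$ and $t=0$. Then $\mu_t$ is the distribution of $p$ in the state $\varphi_t(q)T\varphi_t(q)^*$. Let $\xi$ be an eigenvector of $T$ with positive eigenvalue; it is a Schwartz function. The vectors $\varphi_{t_n}\xi$ are tight in both position and frequency, so they are precompact in $L^2$. Hence $(\varphi_{t_n})$ is precompact in $L^2$ of a fixed interval. Applying this to shifted sequences, we find a subsequence converging in $L^2_{\rm loc}$ to a unimodular function $h$. It remains to show that $h=1$.

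Let $\hat\xi_1(z)=e^{i\pi z^2}\hat\rho(z)$. Strong convergence of unitaries gives trace-norm convergence of the conjugated operators. So $\xi_1(\cdot+t_n)\star\zeta_2$ converges in $L^1$ to a function $\eta$. By (2.2),
$$\hat\eta(w)=\int\frac{h(x+w)}{h(x)}\rho(x)\,dx\qquad(|w|\le1).$$
Since $g$ is a left element, $g*\eta=g*\zeta_2$. Hence $\hat\eta(w)=1$ for $w\in\operatorname{spec}g\cap[-1,1]$. As $\rho>0$ almost everywhere, each such $w$ is a period of $h$.

By (5.5), $g*\rho^{\delta_0}$ is nonconstant for all small $\delta_0$, so $\operatorname{spec}g$ accumulates at $0$. Thus $h$ is constant. Finally, let $t=t_n$ and $s=0$ in
$$\varphi_t(q)^*\varphi_s(p)\varphi_t(q)=\varphi_{s+t}(r)\varphi_s(p),$$
which is a unitary conjugate of (4.1). The limit is $\varphi(p)=h\varphi(p)$, so $h=1$. ∎

## 6. Analyticity

From now on $\varphi_t\to1$ as $t\to-\infty$. By (1.1) and the Riemann–Lebesgue lemma, for every $\eta\in L^1$ the function $\varphi*\eta$ tends to $\int\eta$ at $-\infty$ and to $0$ at $+\infty$.

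**Proposition 4.** *The distribution $\hat\varphi$ is a continuous zero-free function on $\mathbb R\setminus\{0\}$. The function $\varphi$ is regular of some width $Q>0$. With $c=iQ/2$ and $\kappa=\lambda e^{i\pi/4}$,*
$$f(w)=\kappa e^{-i\pi w^2}\varphi(c-w).\tag{6.1}$$

*Proof.* **Continuity.** Let $w\ne0$. If $\hat\eta(0)=1$ and $\hat\eta(w)=0$, then $R_w*\eta$ tends to $1$ at $-\infty$ and, by (4.4), to $0$ at $+\infty$. By (H2) its spectrum is not one-sided. Hence $\operatorname{spec}R_w$ accumulates at $0$ from both sides.

Let $[a,a']\subset\mathbb R\setminus\{0\}$, and let $\hat\zeta$ be smooth and nonzero exactly on $(a,a')$. For each $w\in[a,a']$, choose $z\in\operatorname{spec}R_w$ with $z\ne0$ and $w-z\in(a,a')$. By (2.2) there are Schwartz functions $\xi,\xi'\in\mathcal D$ with $\int\xi=0$, $\operatorname{spec}\xi'\subset(a,a')$ and $\widehat{\xi\star\xi'}(w)\neq0$.

Wiener's lemma gives a finite sum $\zeta=\sum k_j*(\xi_j\star\xi_j')$, and $\xi_j'=l_j*\zeta$, with $k_j,l_j\in L^1$. So $u=\varphi*\zeta$ satisfies
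$$u=\sum_jk_j*\big((\varphi*\xi_j)(l_j*u)\big).$$
Each $\varphi*\xi_j$ vanishes at both ends. Therefore $N_\ell=\sup_s\int_s^{s+\ell}|u|$ satisfies $N_\ell\le\frac12N_\ell+C$, with $C$ independent of $\ell$. Thus $u\in L^1$, and $\hat\varphi$ is continuous away from $0$.

**A symmetry.** The Fourier transform of (4.2) now gives, for $w\neq0$ and $z\ne0,w$,
$$\hat\varphi(w)\hat R_w(z)=e^{i\pi z^2}\hat\varphi(z)\hat\varphi(w-z).\tag{6.2}$$
By Lemma 2, $\hat\varphi\ne0$ on a dense open set. So (6.2) shows that $\hat\varphi$ has no zeros.

Unimodularity gives $\overline{\hat R_w(z)}=e(-zw)\hat R_{-w}(-z)$. Substituting (6.2), we find that $\chi(z)=e^{i\pi z^2}\hat\varphi(-z)/\overline{\hat\varphi(z)}$ satisfies $\chi(z)\chi(w-z)=\chi(w)$. Hence $\chi(z)=e^{-\pi Qz}$ for some $Q\in\mathbb C$. With $G=e^{i\pi z^2}\hat\varphi$, this reads
$$\hat\varphi(-z)=e^{-\pi Qz}\,\overline{G(z)}\qquad(z\neq0).\tag{6.3}$$
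Applying (6.3) twice shows that $Q$ is real.

**Positivity of $Q$.** Let $k\in C_c^\infty$, and let $K$ be the Fourier transform of $e^{i\pi z^2}k$. By (1.1),
$$\langle G,k(\cdot-s)\rangle=\lambda\int e^{i\pi x^2}\,\overline{\varphi(-s-x)}\,K(x)\,dx\ \longrightarrow\ \kappa\int k\qquad(s\to+\infty).$$
On the other hand, $\hat\varphi(-s-\cdot)\to0$ as distributions, by the Riemann–Lebesgue lemma. By (6.3) this forces $Q>0$.

**Decay.** Choose $k\in C_c^\infty(1,2)$ with $\int\hat\varphi k=1$, and pair (6.2) with $k(z)e(-zw)$. The left side is $\hat\varphi(w)\int\varphi(x)\overline{\varphi(x-w)}\hat k(x)\,dx$, and this integral tends to $1$ as $w\to+\infty$.

The right side is the pairing of $\hat\varphi(w-\cdot)$ with a modulation of $e^{i\pi z^2}k\hat\varphi$. The latter is the Fourier transform of a fixed $L^1$ function, so the right side is bounded. Thus $\hat\varphi$ is bounded on $[1,\infty)$. By (6.3), $\hat\varphi(w)=O(e^{\pi Qw})$ as $w\to-\infty$.

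**Continuation.** Split $\hat\varphi$ smoothly into parts supported in $(-\infty,-1]$ and $[-2,\infty)$. This shows that $\varphi$ is the boundary value of a holomorphic function on $0<\operatorname{Im}x<Q/2$, bounded for $\operatorname{Im}x\le Q/2-\varepsilon$.

By (6.2), $\hat R_w(z)=O(e^{-\pi Q|z|})$ at infinity. So each $R_w$ is holomorphic on $|\operatorname{Im}x|<Q/2$ and bounded on closed substrips. In particular $R_w$ is uniformly continuous on $\mathbb R$, and so tends to $1$ at $-\infty$. The formula
$$\varphi(x)=\int_1^2\varphi(x+w)\overline{R_w(x)}\,dw$$
shows that $\varphi$ is continuous and tends to $1$ at $-\infty$. By boundedness, this limit is uniform for $0\le\operatorname{Im}x\le Q/2-\varepsilon$.

The identity $\varphi(x+w)=\varphi(x)R_w(x)$ persists in the strip. A zero of $\varphi$ would therefore spread along a horizontal line, so there are none. The reflection $\varphi(x)=1/\overline{\varphi(\bar x)}$ now shows that $\varphi$ is regular of width $Q$.

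**Formula (6.1).** The Fourier transform of $\varphi(x)=\lambda e^{i\pi x^2}\overline{\varphi(-x)}$ is the identity of tempered distributions $G(z)=\kappa\int e(zy)\overline{G(y)}\,dy$. By (6.3), $\overline{G(-y)}=e^{-\pi Qy}\hat\varphi(y)$ up to a distribution supported at $0$. Hence $G$ is the boundary value of $\kappa\varphi(c-w)$ plus a polynomial.

By Lemma 1, $e^{i\pi w^2}f(w)-\kappa\varphi(c-w)$ is therefore a polynomial. Both terms tend to $0$ as $\operatorname{Re}w\to-\infty$ with $0<\operatorname{Im}w<Q/2$ fixed. So the polynomial is zero. ∎

## 7. The difference equation and the proof of Theorem B

Write $\psi=\varphi-1$ and $G(w)=\kappa\varphi(c-w)=e^{i\pi w^2}f(w)$.

**Lemma 5.** *The function $\psi$ decays exponentially at $-\infty$.*

*Proof.* By Lemma 1, (2.3) holds. It can be rewritten as
$$f(z)\Big(\frac{\varphi(c-w+z)}{\varphi(c-w)}-1\Big)=\int_{\mathbb R}\varphi(x+w)\,e(-z(x+w))\,\overline{\psi(x)}\,dx.$$
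Take $w=-s+iQ/3$ and $|z-iQ/6|\le Q/12$. The right side is $O(E(s))$, where
$$E(s)=\int e^{-\pi Q|x-s|/6}|\psi(x)|\,dx.$$
Cauchy's estimate in $z$ gives $|\varphi'(s+iQ/3)|\le CE(s)$. By reflection, the same bound holds at $s-iQ/3$ for $s\le0$.

Apply the maximum principle to $\varphi'(x)e^{-(x-s)^2}$ on $|\operatorname{Im}x|\le Q/3$. Since $\varphi'$ grows at most exponentially and $E(x)\le e^{\pi Q|x-s|/6}E(s)$ for real $x$, we get
$$|\psi'(s)|\le CE(s)\qquad(s\le0).\tag{7.1}$$

Put $N_n(s)=\sup_x|\psi(x)|e^{-|x-s|/n}$. If $|\psi|\le N_n/2$ near $-\infty$, then $N_n(s)\le\max\{N_n(s)/2,\,Ce^{s/n}\}$, and the lemma follows. So suppose that for every $n$ there is $s_n\le-n$ with $|\psi(s_n)|>N_n(s_n)/2$.

The functions $\psi(s_n+x)/\psi(s_n)$ are bounded by $2e^{|x|/n}$. By (7.1) they are equicontinuous on compact sets. A subsequence converges to a bounded continuous function $u$ with $u(0)=1$.

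Let $\hat\xi_1,\hat\xi_2$ be translates of $e^{-\pi z^2}$, and put $\eta=\xi_1\star\xi_2-\hat\xi_2(0)\xi_1-\hat\xi_1(0)\xi_2$. By the proof of Lemma 1, $\eta$ decays exponentially. By (4.2), $\psi*\eta=(\psi*\xi_1)(\psi*\xi_2)$, and in the limit $u*\eta=0$.

Choose $w\in\operatorname{spec}u$. Then $\hat\eta(w)=0$ for all such $\xi_1,\xi_2$. By (2.2), this means $R_w(x)=1+e^{i\pi w^2}e(wx)$, which contradicts $|R_w|=1$. ∎

For $\alpha>0$, consider the following property.

> $\mathrm H(\alpha)$: $\varphi$ is meromorphic on $|\operatorname{Im}x|<Q/2+\alpha$. Its only pole there is $c$ and its only zero is $-c$, and both are simple. It tends to $1$ as $\operatorname{Re}x\to-\infty$, uniformly on closed substrips.

**Lemma 6.** *$\mathrm H(\alpha)$ holds for some $\alpha>0$. Whenever it holds,*
$$\psi(x)=\int_{\operatorname{Im}z=-y}f(z)e(zx)\,dz\qquad(0<y<\alpha,\ -y<\operatorname{Im}x<Q/2).\tag{7.2}$$

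*Proof.* By Lemma 5 and the Phragmén–Lindelöf principle, $\psi=O(e^{2\pi y_0\operatorname{Re}x})$ on the left half of the strip $|\operatorname{Im}x|\le Q/4$, for some $y_0\in(0,Q/4)$.

Split the integral defining $f$ at $\operatorname{Re}x=0$. This continues $f$ to $\operatorname{Im}w>-y_0$, with at most exponential growth and the single polar part $-1/(2\pi iw)$. For $\operatorname{Im}w=-y\in(-y_0,0)$,
$$f(w)=\int_{\operatorname{Im}x=y_1}\psi(x)e(-wx)\,dx\qquad(-y<y_1\le Q/4).$$
Hence $|G(w)|\le Ce^{2\pi(y+y_1)\operatorname{Re}w}$, where $y+y_1>0$ may be taken arbitrarily small.

By (6.1), $\varphi$ continues across $\operatorname{Im}x=Q/2$. It grows subexponentially to the left on the line $\operatorname{Im}x=Q/2+y$. Since $\psi$ decays exponentially on $\mathbb R$, the Phragmén–Lindelöf principle gives $\psi\to0$ to the left on closed strips between $\mathbb R$ and any lower line.

The identity
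$$\varphi(x)=\lambda e^{i\pi x^2}\,\overline{\varphi(-\bar x)}\tag{7.3}$$
controls the right end. So $\varphi$ has finitely many zeros in such a strip. By Proposition 4, none has $0\le\operatorname{Im}x\le Q/2$. Reflection in $\mathbb R$ now gives $\mathrm H(\alpha)$ for small $\alpha$.

Formula (7.2) for small $y$ is Fourier inversion. The general case follows by shifting the contour and continuing in $x$. ∎

Let $\alpha\in(0,\infty]$ be maximal such that $\mathrm H(\alpha)$ holds.

**Lemma 7.** *The number $\alpha$ is finite. There is $b\in\mathbb C$ with $\operatorname{Re}b=\alpha$ such that (1.2) holds with $\beta=b$.*

*Proof.* Fourier inversion in (2.3) gives
$$G(w)\frac{\varphi(x)}{\varphi(x-w)}=\int f(z)G(w-z)e(zx)\,dz,$$
along a horizontal line with $0<\operatorname{Im}z<\operatorname{Im}w$. By (6.1), the integrand decays exponentially at both ends when $\operatorname{Im}x<Q/2$ and $\operatorname{Im}(x-w)>-Q/2$.

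Move the contour below $z=0$, move $w$ into the lower half-plane, and then move the contour above $z=w$. The two residues give
$$G(w)D(w,x)=J(w,x),\tag{7.4}$$
where
$$D=\frac{\varphi(x)}{\varphi(x-w)}-1-e^{-i\pi w^2}e(wx),\qquad J=\int_{\operatorname{Im}z=\frac12\operatorname{Im}w}f(z)G(w-z)e(zx)\,dz.$$
Both $D$ and $J$ are holomorphic on the convex domain
$$-2\alpha<\operatorname{Im}w<0,\qquad-\tfrac Q2-\alpha<\operatorname{Im}x<\tfrac Q2,\qquad-\tfrac Q2<\operatorname{Im}(x-w)<\tfrac Q2+\alpha .$$

*Suppose first that $\alpha=\infty$.* Setting $x=-c$ in (7.4) gives
$$G(w)\big(1+e^{-i\pi w^2+\pi Qw}\big)=-\int_{\operatorname{Im}z=\frac12\operatorname{Im}w}f(z)e^{\pi Qz}G(w-z)\,dz.\tag{7.5}$$
Let $M(Y)=1+\sup\{|G(w)|:-Y\le\operatorname{Im}w\le-Q\}$, which is finite. By (7.3),
$$|G(-u-iy)|=e^{-(2\pi y+\pi Q)u}|G(u-iy)|.\tag{7.6}$$
So $|f(z)e^{\pi Qz}|\le M(y)e^{-\pi Q|\operatorname{Re}z|}$ on the line $\operatorname{Im}z=-y\le-Q$.

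Take $Y$ large with $Y(Y-Q)\in2\mathbb Z$, and $w=u-iY$ with $u\ge0$. The bracket in (7.5) equals $1+e^{-i\pi u^2}e^{-(2\pi Y-\pi Q)u}$, which has modulus at least $\frac12$. By (7.5), (7.6) and the maximum principle, $M(Y)\le CM(Y/2)^2$.

Such values of $Y$ are eventually less than $1$ apart. Hence $M(Y)\le CM((Y+1)/2)^2$ for all large $Y$, which gives $\log M(Y)=O(Y)$. So for some real $C'$, the function $G(w)e^{-iC'w}$ is bounded on $\operatorname{Im}w<-Q$. By (7.6) it decays exponentially to the left, contradicting (H1).

*Thus $\alpha<\infty$.* The quotient $J/D$ does not depend on $x$, and it continues $G$ meromorphically to $\operatorname{Im}w>-2\alpha$. The continuation has no zeros with $\operatorname{Im}w<0$, because $J(w,\cdot)$ is the Fourier transform of a nonzero function. It can have a pole at $w$ only if $D(w,\cdot)\equiv0$.

Given $y\in(0,\alpha)$, fix $x$ with $\operatorname{Im}x=Q/4-y$ and $\varphi(x)\ne1$. Let $\operatorname{Re}w\to+\infty$ with $\operatorname{Im}w$ near $-2y$. Then $D\to\varphi(x)-1$. Meanwhile $J$ stays bounded, since $f(z)e(zx)$ is integrable and $G(w-z)$ is bounded on the contour. So $G(w)$ stays bounded.

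By Vitali's theorem, $\varphi\to1$ to the left on closed substrips of $0\le\operatorname{Im}x<Q/2+2\alpha$. By (7.3), each such substrip contains finitely many poles. The maximality of $\alpha$ therefore forces a pole of $G$ at some $w=-ib$ with $\operatorname{Re}b=\alpha$. The identity $D(-ib,\cdot)\equiv0$ is (1.2) with $\beta=b$. ∎

### End of the proof of Theorem B

On the strip $|\operatorname{Im}x|<(Q+\alpha)/2$ we have
$$\frac{\varphi(x-ib/2)}{\varphi(x+ib/2)}=1+e^{2\pi bx}.$$
By $\mathrm H(\alpha)$, the left side has exactly two zeros there, counted with multiplicity, namely $\pm i(Q-b)/2$. The zeros of the right side are $i(n+\frac12)/b$ for $n\in\mathbb Z$. Therefore
$$Q=b\pm b^{-1}\qquad\text{and}\qquad3\operatorname{Re}b^{-1}\ge Q+\operatorname{Re}b.\tag{7.7}$$

**Case $Q=b+b^{-1}$.** Since $Q$ is real, $b>0$ or $|b|=1$. The quotient $\varphi/\Phi_b$ is $ib$-periodic. It is holomorphic and bounded on $|\operatorname{Im}x|\le\frac12\operatorname{Re}b$, and tends to $1$ at $-\infty$. By Liouville's theorem, $\varphi=\Phi_b$.

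**Case $Q=b-b^{-1}$.** Since $Q>0$, the number $b$ is real and $b>1$. By (7.7), $b^2\le2$. On $|\operatorname{Im}x|\le b/2$, the function $\Psi_b$ of Section 3 has just the pole $c$ and the zero $-c$, as $\varphi$ does. The same Liouville argument gives $\varphi=\Psi_b$.

Use (7.2) with $b^{-1}<y<b=\alpha$. As $x\to-\infty$ along $\mathbb R$, it gives $\varphi(x-i/2b)=1+o(v)$, where $v=e^{2\pi x/b}$. The left side of (3.1) equals $|\varphi(x-i/2b)|^2$, so it is $1+o(v)$. The right side is
$$1+(2\cos2\theta-1)v+O(v^2).$$
Hence $\cos2\theta=\frac12$. Since $\theta=\pi/b^2\in[\pi/2,\pi)$, this forces $\theta=5\pi/6$. So $b^2=6/5$ and $\varphi=\Phi_E$.

Undoing the reflection made in Proposition 3, we see that every solution is on the list. Conversely, $1$ and $\Phi_b(\pm x)$ are known solutions, and $\Phi_E(\pm x)$ are solutions by Theorem A. ∎
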